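\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{{\rm ac}}
\newcommand{\1}{\mathbf 1}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
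\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[Radiation for the cubic Szeg\H{o} equation]{The cubic Szeg\H{o} equation on the real line: long time behaviour on the Hardy class and the form of the radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37K15, secondary 47B35, 35B40}
\keywords{Cubic Szeg\H{o} equation, Hankel operators, continuous spectrum, radiation}

\begin{abstract}
We describe the long time distribution of mass for the cubic Szeg\H{o} equation on the line, for every initial datum in the Hardy class $H^2$. The part of the solution carried by the point spectrum of the Lax operator moves ballistically, the singular continuous part escapes sublinearly in time average, and the absolutely continuous part remains confined. The time average of the mass density converges to an explicit function. For generic data with finitely many jumps we find the asymptotics of the confined part in the $L^2$ norm: it is a modulated multiphase wave, with frequencies of order $t$.
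\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{sec.a}

\subsection{The equation and its spectral measure}
Let $H^2(\bbR)\subset L^2(\bbR)$ be the Hardy class of the upper half-plane and $\bbP$ the orthogonal projection onto it. The cubic Szeg\H{o} equation
\begin{equation}
i\partial_tu=\bbP(\abs{u}^2u)
\label{a1}
\end{equation}
is due to G\'erard and Grellier \cite{GG1} on the circle and to Pocovnicu \cite{P1,P2} on the line. Its Lax operator is the anti-linear Hankel operator $H_uf=\bbP(u\overline f)$. G\'erard and Pushnitski \cite{GP1} found an explicit formula for the solution and used it to extend the flow to all of $H^2(\bbR)$. They pointed to the long time dynamics as an open problem.

For data in the Sobolev class $W^{1/2,2}$, the operator $H_u^2$ is compact. If its positive eigenvalues are simple, the solution splits into solitons and breathers, with nothing left over \cite{GG3}. In the full Hardy class, $H_u^2$ can have continuous spectrum. This paper is about the corresponding part of the solution, the \emph{radiation}.

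Throughout, $u\in H^2(\bbR)$ is the initial datum and $u(t)$, $t\geq0$, is the solution. We write $M_t=H_{u(t)}^2$ and $M=M_0$; these are self-adjoint operators, possibly unbounded. The spectral measure
$$
\mu(E)=\jap{\1_E(M_t)u(t),u(t)}
$$
does not depend on $t$. Let $\sigma_j>0$ be its atoms and put $c_j=\mu(\{\sigma_j\})/2\pi$. Projecting $u(t)$ onto the eigenspaces and onto the singular continuous and absolutely continuous subspaces of $M_t$, we get an orthogonal decomposition
$$
u(t)=\sum_ju_j(t)+u_{\rm sc}(t)+u_\ac(t),
$$
in which each term has constant norm. At $t=0$ we omit the argument.

\subsection{Main result for arbitrary data}
We will see that for a.e.\ $\lambda>0$ the vague limit of measures on the $x$-axis
\begin{equation}
d\nu_\lambda(x)=\lim_{\eps\to0_+}\frac\eps\pi\bigl|\bigl((M-\lambda-i\eps)^{-1}u\bigr)(x)\bigr|^2dx
\label{a2}
\end{equation}
exists and has total mass $\mu'(\lambda)$. Define $d$ and the spectral shift function $g$ by
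\begin{equation}
d(z,\lambda)=1+\int_\bbR\frac{d\nu_\lambda(x)}{x-z}=\exp\int_\bbR\frac{g(x,\lambda)}{x-z}\,dx,\qquad \Im z>0,\quad 0\leq g\leq1.
\label{a3}
\end{equation}

\begin{theorem}\label{thm.a1}
Let $u\in H^2(\bbR)$, $\eps>0$ and $R>0$. Then:
\begin{enumerate}[\rm (i)]
\item each $u_j$ travels with speed $c_j$:
$$\lim_{t\to\infty}\int_{\abs{x-c_jt}>\eps t}\abs{u_j(t,x)}^2dx=0;$$
\item $u_\ac$ is confined:
$$\lim_{N\to\infty}\ \sup_{t\geq0}\int_{\abs x>N}\abs{u_\ac(t,x)}^2dx=0;$$
\item $u_{\rm sc}$ escapes with zero speed:
$$
\lim_{t\to\infty}\int_{\abs x>\eps t}\abs{u_{\rm sc}(t,x)}^2dx=0,\qquad
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{\abs x<R}\abs{u_{\rm sc}(t,x)}^2dx\,dt=0;
$$
\item in the sense of vague convergence of measures,
$$
\frac1T\int_0^T\abs{u(t,x)}^2dt\to\int_0^\infty g(x,\lambda)\,d\lambda,\qquad T\to\infty,
$$
and the limit has total mass $\norm{u_\ac}^2$.
\end{enumerate}
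\end{theorem}

The point spectrum and the absolutely continuous spectrum thus exchange the roles they have in quantum mechanics. As an illustration of (iv), if all $\nu_\lambda$ are concentrated at the origin, then the limit vanishes for $x<0$ and equals the distribution function $\abs{\{\lambda:\mu'(\lambda)>x\}}$ for $x>0$. In this generality $u_j(t)$ need not approach a soliton, see Remark~\ref{rmk.d1}.

\subsection{Main result for data with jumps}
Fix distinct points $x_1,\dots,x_K\in\bbR$, non-zero numbers $\kappa_1,\dots,\kappa_K\in\bbC$ and $\frac12<s<\frac32$. We consider the data
\begin{equation}
\wh u(\xi)=\frac2{\xi+2}\sum_{k=1}^K\kappa_ke^{-ix_k\xi}+\wh r(\xi),\quad\xi>0,\qquad r\in H^2(\bbR)\cap W^{s,2}(\bbR).
\label{a4}
\end{equation}
For instance, $\bbP f$ has this form if $f$ is piecewise smooth and compactly supported, with jumps $2i\kappa_k$ at $x_k$. The numbers $\abs{\kappa_k}^2$ are called \emph{thresholds}. Put $\gamma=(2s-1)/4$. We call $u$ \emph{non-resonant} if the norm of $(M-\lambda)^{-1}$ from $W^{\gamma,2}$ to $W^{-\gamma,2}$ stays bounded as $\lambda\notin\bbR$ approaches any threshold. This holds for an open dense set of $r$ (Lemma~\ref{lma.e2}).

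Next, we define the waves that make up the radiation. Let
$$
\lambda_1>\dots>\lambda_{2n}\geq0,\qquad\abs{\omega_1}=\dots=\abs{\omega_{2n}}=1.
$$
By Lemma~\ref{lma.f1}, there is a unique pair of polynomials $P$, $S$, with $\deg P<n$ and $S$ monic of degree $n$, such that
\begin{equation}
\sqrt{\lambda_j}\,P(\lambda_j)=\omega_jS(\lambda_j),\qquad j=1,\dots,2n.
\label{a5}
\end{equation}
Let $U\bigl((\lambda_j,\omega_j)_{j\leq2n}\bigr)$ be the coefficient of $\lambda^{n-1}$ in $P$, with $U=0$ if $n=0$. For $n=1$,
$$
U=\frac{\lambda_1-\lambda_2}{\sqrt{\lambda_1}\,\overline{\omega_1}-\sqrt{\lambda_2}\,\overline{\omega_2}}\,.
$$

\begin{theorem}\label{thm.a2}
Let $u$ be a non-resonant datum of the form \eqref{a4}.
\begin{enumerate}[\rm (i)]
\item We have $u_{\rm sc}=0$, and $g$ is the indicator function of a set $\Omega$. For a.e.\ $x$, the section $\Omega_x$ is a union of $N(x)\leq\infty$ intervals,
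$$
\Omega_x=(\lambda_2(x),\lambda_1(x))\cup(\lambda_4(x),\lambda_3(x))\cup\cdots,\qquad\lambda_1(x)>\lambda_2(x)>\cdots\geq0.
$$
\item There are measurable unimodular functions $\omega_j(x)$ such that
$$
V_n(t,x)=\1_{[-n,n]}(x)\;U\Bigl(\bigl(\lambda_j(x),\ \omega_j(x)e^{-it\lambda_j(x)}\bigr)_{j\leq2\min(n,N(x))}\Bigr)
$$
satisfies
\begin{equation}
\boxed{\lim_{n\to\infty}\limsup_{t\to\infty}\norm{u_\ac(t)-V_n(t)}_{L^2(\bbR)}=0.}
\label{a6}
\end{equation}
\item All of the radiation is at frequencies of order $t$:
$$
\lim_{R\to\infty}\limsup_{t\to\infty}\int_{\xi\notin[t/R,Rt]}\abs{\wh{u_\ac}(t,\xi)}^2d\xi=0.
$$
\item Suppose also that all $\sigma_j$ exceed $\max_k\abs{\kappa_k}^2$ and that the $c_j$ are distinct. Then there are finitely many atoms, and for some $a_j\neq0$ and $\Im z_j<0$,
$$
\lim_{n\to\infty}\limsup_{t\to\infty}\Bigl\|u(t)-\sum_j\frac{a_je^{-it\sigma_j}}{x-c_jt-z_j}-V_n(t)\Bigr\|_{L^2(\bbR)}=0.
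$$
\end{enumerate}
\end{theorem}

The phases $\omega_j(x)$ are given in terms of the datum by \eqref{g2}. Where $\Omega_x$ is a single interval starting at zero, the profile has the form $v(x)e^{-it\abs{v(x)}^2}$. This solves \eqref{a1} with the projection $\bbP$ deleted. Here is an example.

\begin{corollary}\label{cor.a3}
Let $\wh u(\xi)=2/(\xi+2)$ for $\xi>0$. Then, for some unimodular function $\omega$,
$$
u(t,x)-\1_{x>0}\,\frac{\omega(x)}{\cosh\pi x}\exp\Bigl(-\frac{it}{\cosh^2\pi x}\Bigr)\to0\quad\text{in }L^2(\bbR),\quad t\to\infty.
$$
\end{corollary}

We do not know whether the time averages in Theorem~\ref{thm.a1} can be removed in general. Resonant thresholds, and the shape of $u_j(t)$ for embedded eigenvalues, are not treated here.

\subsection{Methods used in the proof}
The explicit formula of \cite{GP1} identifies the position operator at time $t$ with a trace class perturbation of the initial one. Confinement follows from a trace norm bound for its commutator with the resolvent of $M$. Part (iv) of Theorem~\ref{thm.a1} is a Szeg\H{o} limit theorem, in the continuous form due to Kac \cite{K}, for the perturbation determinant. The use of scattering limits and of the function $g$ for a pair of almost commuting operators is in the spirit of Carey and Pincus \cite{CP}.

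For Theorem~\ref{thm.a2} we derive a $2\times2$ Riemann--Hilbert problem in the spectral variable, in which $x$ is merely a parameter. Its solution is akin to the matrix of Adamyan, Arov and Krein \cite{AAK}. We conjugate by a scalar function, as in the method of Deift and Zhou \cite{DZ}, and conclude by compactness and a Liouville argument.

\subsection{Relation to other results}
Soliton resolution for \eqref{a1} was proved for generic rational data in \cite{P2}. The closest earlier work is the soliton and breather resolution of G\'erard and Grellier \cite{GG3}, and our short treatment of solitons in Section~\ref{sec.g4} follows their approach. Growth of Sobolev norms of order $>1/2$ was found in \cite{P2,GP2}; in Theorem~\ref{thm.a2}(iii) the mass itself moves to high frequencies. All these works concern compact Hankel operators. On the circle, G\'erard, Pushnitski and Treil \cite{GPT} showed that solutions with non-compact $H_u$ can fail to be almost periodic.

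Explicit formulas have also given soliton resolution for the Benjamin--Ono equation \cite{GGM}, where the radiation disperses, and for half-wave maps \cite{HWM}. The spectral theory of self-adjoint Hankel operators with jumps is due to Howland \cite{H} and to Pushnitski and Yafaev \cite{PY}. Section~\ref{sec.e} adapts the multichannel scheme of \cite{PY} to obtain analytic continuation.

\subsection{Notation}
Inner products are linear in the first argument, $\norm\cdot_1$ is the trace norm, and $\wh f(\xi)=\int fe^{-ix\xi}dx$. The half-planes are $\bbC_\pm$, and $z$ denotes a point of $\bbC_+$. For $f\in L^1+L^2$ we set $\bbP f(z)=\frac1{2\pi i}\int\frac{f(x)}{x-z}dx$. The reproducing kernel $v_z$ of $H^2(\bbR)$ satisfies $\norm{v_z}^2=1/(4\pi\Im z)$, and $T_bf=\bbP(bf)$. Standard facts are gathered in Appendix~\ref{app}.

\section{The explicit formula and its consequences}\label{sec.b}

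\subsection{Known results}
Let $A$ be multiplication by $x$ in $H^2(\bbR)$ and let $R_z=(A^*-z)^{-1}$, so that $R_z^*f=f/(x-\overline z)$. For $f\in\Dom A^*$ put $I_+(f)=\wh f(0_+)$. If $L$ is bounded and self-adjoint, then $\norm{(A^*+L-z)^{-1}}\leq1/\Im z$. For $h\in H^2(\bbR)$, write $h_\tau=e^{-i\tau M}h$ and
$$
L_h(t)=\frac1{2\pi}\int_0^t\jap{\cdot,h_\tau}h_\tau\,d\tau,\qquad L(t)=L_u(t).
$$
Finally, set
\begin{equation}
J_tf(z)=\frac1{2\pi i}I_+\bigl[(A^*+L(t)-z)^{-1}f\bigr].
\label{b1}
\end{equation}
We use the following results of \cite{GP1}.
\begin{enumerate}[\rm (a)]
\item (Theorems 1.1 and 4.1.) The flow is continuous on $H^2(\bbR)$ and preserves the norm, and $u(t)=J_te^{-itM}u$.
\item (Section 3.) On its maximal domain, $H_u$ is self-adjoint in the anti-linear sense; in particular $\jap{H_uf,f'}=\jap{H_uf',f}$. Rational functions with no pole other than $-i$ form a core. The map $u\mapsto H_u^2$ is continuous in the strong resolvent sense.
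\item (Sections 4--7.) The Cayley transform $\Sigma_t=(A+L(t)-i)(A+L(t)+i)^{-1}$ is an isometry, and $\Ker\Sigma_t^*$ is spanned by a unit vector $q_t$ such that
$$
J_tf(z)=(4\pi)^{-1/2}\jap{(A^*+L(t)-i)(A^*+L(t)-z)^{-1}f,q_t}.
$$
(The proof of Lemma 4.2 there applies to every $f$.) Here $q_0=i/(\sqrt\pi(x+i))$. The operator $\calH=e^{-itM}H_u$ satisfies
$$
\calH\Sigma_t=\Sigma_t^*\calH,\qquad\sqrt{4\pi}\,\calH q_t=(I-\Sigma_t^*)e^{-itM}u.
$$
The closed span $X_t$ of the orthonormal system $\{\Sigma_t^nq_t\}_{n\geq0}$ reduces $\calH$ and contains $e^{-itM}u$. On $X_t^\perp$, the operator $\Sigma_t$ is unitary.
\item (Section 2; see also \cite{P1}.) Rational data give rational solutions, and these satisfy $\partial_tH_u=[B_u,H_u]$ with $B_u=-iT_{\abs u^2}+\frac i2H_u^2$. For rational $u$,
$$
H_u^2=T_{\abs u^2}-T_uT_{\overline u},\qquad[A^*,H_u^2]f=\tfrac i{2\pi}\bigl(I_+(f)H_uu-\jap{f,u}u\bigr).
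$$
\end{enumerate}
We note a supplement to (b). If $u^{(n)}\to u$ and $\lambda\notin[0,\infty)$, then
\begin{equation}
H_{u^{(n)}}(H_{u^{(n)}}^2-\lambda)^{-1}\to H_u(H_u^2-\lambda)^{-1}\quad\text{strongly.}
\label{b2}
\end{equation}
Indeed, the norms of the images of a vector converge by (b). Weak convergence follows by pairing with rational functions and using the symmetry.

\subsection{Unitarity of $J_t$}
For smoother data the next lemma is contained in \cite{GP1,GG3}. See \cite{GP3} for the role of this property in other equations.

\begin{lemma}\label{lma.b1}
For every $u\in H^2(\bbR)$ the operator $J_t$ is unitary, and
$$
J_t(A+L(t))J_t^*=A,\qquad J_t\calH J_t^*=H_{u(t)},\qquad J_tMJ_t^*=M_t.
$$
\end{lemma}
\begin{proof}
With $\zeta=\frac{z-i}{z+i}$, we have $(A^*+L(t)-i)(A^*+L(t)-z)^{-1}=\frac{2i}{z+i}(I-\zeta\Sigma_t^*)^{-1}$. Hence $J_t$ vanishes on $X_t^\perp$ and maps $\{\Sigma_t^nq_t\}$ onto the orthonormal basis $\{\Sigma_0^nq_0\}$.

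Since $X_t$ reduces $\calH^2=M$, it contains all the vectors $e^{-i\tau M}u$. So $L(t)$ vanishes on $X_t^\perp$. This subspace is invariant under $(A+L(t)+i)^{-1}$, and therefore $\Sigma_t=\Sigma_0$ on it. But $\Sigma_0$ is a shift and has no unitary part. Thus $X_t^\perp=\{0\}$, $J_t$ is unitary and $J_t\Sigma_tJ_t^*=\Sigma_0$, which is the first identity.

By (a) and (c),
$$
\sqrt{4\pi}\,J_t\calH J_t^*\Sigma_0^nq_0=(\Sigma_0^*)^n(I-\Sigma_0^*)u(t)=\sqrt{4\pi}\,H_{u(t)}\Sigma_0^nq_0.
$$
The two self-adjoint operators agree on a core of $H_{u(t)}$, so they are equal. Squaring gives the last identity.
\end{proof}

In particular $\1_E(M_t)u(t)=J_te^{-itM}\1_E(M)u$, and $\mu$ is conserved.

\subsection{A commutator}
\begin{lemma}\label{lma.b2}
Let $u\in H^2(\bbR)$ and $Y=(M+1)^{-1}$. Then
\begin{equation}
[Y,R_z]=\jap{\cdot,Yv_z}H_uYR_z^*u+\tfrac i{2\pi}\jap{\cdot,YR_z^*u}YR_zu.
\label{b3}
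\end{equation}
Consequently $\norm{[Y,R_{iy}]}_1\leq Cy^{-3/2}$ for $y\geq1$, where $C$ depends only on $\norm u$.
\end{lemma}
\begin{proof}
The definition of $H_u$ gives
\begin{equation}
R_zH_u=H_uR_z^*\quad\text{on }\Dom H_u.
\label{b4}
\end{equation}
For rational $u$ we have $[Y,R_z]=-YR_z[A^*,M]R_zY$. So \eqref{b3} follows from (d), \eqref{b4} and $I_+(R_zf)=2\pi if(z)$. The general case follows from (b) and \eqref{b2}. For the estimate, use $\norm{H_uY}\leq\frac12$.
\end{proof}

\subsection{Asymptotic velocities}
Let $\mathcal V=\frac1{2\pi}\sum_j\jap{\cdot,u_j}u_j$, so that $\mathcal Vu_j=c_ju_j$.

\begin{lemma}\label{lma.b3}
\begin{enumerate}[\rm (i)]
\item For $f\in H^2(\bbR)$, the image of $\abs{J_tf}^2dx$ under $x\mapsto x/t$ converges weakly, as $t\to\infty$, to the spectral measure of $\mathcal V$ and $f$.
\item If $h$ lies in the continuous subspace of $M$, the image of $\abs{J_te^{-itM}h}^2dx$ converges weakly to the point mass $\norm h^2$ at zero.
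\item $H_uu_j$ is a multiple of $u_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The mean ergodic theorem in the Hilbert--Schmidt class gives $L(t)/t\to\mathcal V$. Hence $t^{-1}(A+L(t))f\to\mathcal Vf$ on the dense set $\Dom A$. The resolvents at $\overline z$ are uniformly bounded, so they converge strongly. By Lemma~\ref{lma.b1},
\begin{equation}
\int\frac{J_tf\,\overline{J_tf'}}{x/t-z}\,dx\to\jap{(\mathcal V-z)^{-1}f,f'}.
\label{b5}
\end{equation}
This proves (i).

By \eqref{b4}, the form $\jap{R_zH_{u(t)}\,\cdot\,,\,\cdot\,}$ is symmetric. Evaluate it on $J_tf$ and $J_te^{-itM}f'$, where $f,f'\in\Dom H_u$. With $tz$ in place of $z$, we get
\begin{equation}
\int\frac{J_te^{-itM}H_uf\ \overline{J_te^{-itM}f'}}{x/t-z}\,dx=\int\frac{J_tH_uf'\ \overline{J_tf}}{x/t-z}\,dx\to\jap{(\mathcal V-z)^{-1}H_uf',f}.
\label{b6}
\end{equation}
Take $f\in\Dom M$ in the continuous subspace and $f'=H_uf$. The limit is then $-\norm{H_uf}^2/z$. Such vectors $H_uf$ are dense in the continuous subspace, and (ii) follows.

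For $f,f'\in\Ker(M-\sigma_j)$, a comparison of \eqref{b5} and \eqref{b6} gives $\jap{\mathcal VH_uf,f'}=\jap{\mathcal VH_uf',f}$. With $f=u_j$ and $f'\perp u_j$, this reads $0=c_j\jap{H_uu_j,f'}$. Since $H_u$ preserves the eigenspace, we obtain (iii).
\end{proof}

\section{A Riemann--Hilbert problem in the spectral variable}\label{sec.c}

\subsection{The matrix $\Psi$}
For $\lambda\notin[0,\infty)$, set
$$
w_\lambda=(M-\lambda)^{-1}u,\quad\phi_\lambda=1-H_uw_{\overline\lambda},\quad\psi_\lambda=1+\bbP(\overline uw_\lambda),\quad\chi_\lambda=\bbP(\overline u\phi_\lambda),
$$
$$
\Psi(z,\lambda)=\begin{pmatrix}\phi_\lambda(z)&w_\lambda(z)\\ \chi_\lambda(z)&\psi_\lambda(z)\end{pmatrix}.
$$
The entries are expressed through matrix elements of the resolvent:
\begin{equation}
\begin{gathered}
w_\lambda(z)=\jap{(M-\lambda)^{-1}u,v_z},\qquad\phi_\lambda(z)=1-\jap{(M-\lambda)^{-1}H_uv_z,u},\\
\psi_\lambda(z)=1+\jap{(M-\lambda)^{-1}u,uv_z},\\
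\chi_\lambda(z)=-\jap{(M+1)(M-\lambda)^{-1}H_uw_{-1},uv_z}.
\end{gathered}
\label{c1}
\end{equation}
So $\Psi$ is analytic in $\lambda$ and has boundary values $\Psi_\pm$ from $\bbC_\pm$ almost everywhere. For bounded $\lambda$, the norms of $w_\lambda$ and $\phi_\lambda-1$ are at most $C\norm u/\abs{\Im\lambda}$. By \eqref{b2}, these functions depend continuously on $u$. On the real $x$-axis we write $f_\lambda^*=\overline{f_{\overline\lambda}}$.

\begin{lemma}\label{lma.c1}
We have $\det\Psi=1$,
\begin{equation}
\abs{\phi_{-y}}^2+y\abs{w_{-y}}^2=1\quad\text{a.e.\ on }\bbR,\quad y>0,
\label{c2}
\end{equation}
and
\begin{equation}
\Psi(\cdot,\zeta)^{-1}\Psi(\cdot,\lambda)=I+(\lambda-\zeta)\,\bbP\begin{pmatrix}-w_\zeta w_\lambda^*&-\zeta^{-1}w_\lambda\phi_\zeta^*\\ \phi_\lambda w_\zeta^*&w_\lambda w_\zeta^*\end{pmatrix}.
\label{c3}
\end{equation}
\end{lemma}
\begin{proof}
By continuity, we may assume that $u$ is rational. The definitions give
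$$
\bbP(uw_\lambda^*)=1-\phi_\lambda,\qquad\bbP(u\phi_\lambda^*)=-\lambda w_\lambda.
$$
Since $f=\bbP f+\overline{\bbP\overline f}$, it follows that on the real line
\begin{equation}
\psi_\lambda=\phi_\lambda^*+\overline uw_\lambda,\qquad\chi_\lambda=\overline u\phi_\lambda+\lambda w_\lambda^*.
\label{c4}
\end{equation}
Compute each of $\bbP(u\phi_\lambda^*w_\zeta^*)$, $\bbP(u\phi_\lambda^*\phi_\zeta^*)$, $\bbP(uw_\lambda^*w_\zeta^*)$ in two ways, projecting first the product of $u$ with one factor or with the other. This gives
\begin{gather*}
\bbP(\phi_\zeta\phi_\lambda^*-1)=\lambda\bbP(w_\lambda w_\zeta^*),\qquad\lambda\bbP(w_\lambda\phi_\zeta^*)=\zeta\bbP(w_\zeta\phi_\lambda^*),\\
\bbP(\phi_\lambda w_\zeta^*)=\bbP(\phi_\zeta w_\lambda^*).
\end{gather*}
By \eqref{c4}, the adjugate of $\Psi(\cdot,\zeta)$ times $\Psi(\cdot,\lambda)$ equals
$$
\begin{pmatrix}\phi_\lambda\phi_\zeta^*-\lambda w_\zeta w_\lambda^*&w_\lambda\phi_\zeta^*-w_\zeta\phi_\lambda^*\\ \lambda\phi_\zeta w_\lambda^*-\zeta\phi_\lambda w_\zeta^*&\phi_\zeta\phi_\lambda^*-\zeta w_\lambda w_\zeta^*\end{pmatrix}.
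$$
This matrix minus $I$ has entries in $H^2(\bbR)$, so it is unchanged by $\bbP$. By the three identities above, the matrix equals the right hand side of \eqref{c3}. Taking $\zeta=\lambda$ gives $\det\Psi=\phi_\lambda\phi_\lambda^*-\lambda w_\lambda w_\lambda^*=1$, which includes \eqref{c2}.
\end{proof}

Define the \emph{jump matrix}, for a.e.\ $\eta>0$, by
$$
G(z,\eta)=\Psi_-(z,\eta)^{-1}\Psi_+(z,\eta)=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
$$
Taking $\lambda=\overline\zeta=\eta+i\eps$ in \eqref{c3}, we find
\begin{equation}
d(z,\eta)-1=\lim_{\eps\to0_+}\frac\eps\pi\int\frac{\abs{w_{\eta+i\eps}(x)}^2}{x-z}\,dx=\lim_{\eps\to0_+}\frac\eps\pi\jap{R_zw_{\eta+i\eps},w_{\eta+i\eps}}.
\label{c5}
\end{equation}
For a.e.\ $\eta$, this limit exists for a countable dense set of $z$, and $\frac\eps\pi\norm{w_{\eta+i\eps}}^2\to\mu'(\eta)$. So the vague limit \eqref{a2} exists, $\nu_\eta(\bbR)\leq\mu'(\eta)$, and $d$ is the function in \eqref{a3}.

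\subsection{Time evolution}
Let $\Psi^t$ be the matrix associated with $u(t)$, and let $D_t=\diag(e^{-it\lambda},1)$.

\begin{lemma}\label{lma.c2}
For each $z$ and $t$, the function $\Psi^tD_t(\Psi^0)^{-1}$ is entire in $\lambda$. Hence
\begin{equation}
\Psi^t_+=\Psi^t_-\begin{pmatrix}a&be^{-it\lambda}\\ce^{it\lambda}&d\end{pmatrix},
\label{c6}
\end{equation}
where $a,b,c,d$ correspond to the initial datum.
\end{lemma}
\begin{proof}
Let the datum be rational. In this calculation all objects are taken at time $t$. By (d), both $u$ and $w_\lambda$ solve $\partial_tf=(B_u-\frac i2H_u^2)f$, while $H_uw_{\overline\lambda}$ solves $\partial_tf=(B_u+\frac i2H_u^2)f$. These two generators are $-i(H_u^2+T_uT_{\overline u})$ and $-iT_uT_{\overline u}$. Therefore
$$
i\partial_tw=\lambda w+u\psi,\qquad i\partial_t\phi=u\chi.
$$
Also $i\partial_t\overline u=\widetilde u-\abs u^2\overline u$, where $\widetilde u=\bbP(\abs u^2\overline u)$. Differentiating \eqref{c4}, we find
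\begin{align*}
i\partial_t\psi&=-\overline u(u\phi^*+\lambda w)+(\widetilde u-\abs u^2\overline u)w+\overline u(\lambda w+u\psi)=\widetilde uw,\\
i\partial_t\chi&=(\widetilde u-\abs u^2\overline u)\phi+\abs u^2\chi-\lambda\bigl(\lambda w^*+\overline u(\phi+uw^*)\bigr)=\widetilde u\phi-\lambda\chi.
\end{align*}
Thus
$$
i\partial_t(\Psi^tD_t)=\begin{pmatrix}\lambda&u(t,z)\\ \widetilde u(t,z)&0\end{pmatrix}\Psi^tD_t.
$$
So $\Psi^tD_t(\Psi^0)^{-1}$ is the fundamental solution of this system, and it is entire in $\lambda$.

Approximate a general datum by rational ones. The corresponding entire functions converge off the real axis, and they are uniformly $O(\abs{\Im\lambda}^{-2})$ on bounded sets. By Lemma~\ref{lma.A1} they form a normal family, so the limit is entire.
\end{proof}

\section{Proof of Theorem~\ref{thm.a1}}\label{sec.d}

Lemma~\ref{lma.b3} gives part (i) and the first half of (iii).

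\subsection{The scattering limit of $R_z$}
By Lemma~\ref{lma.b2} and Pearson's theorem, the strong limit
$$
R_z^+=\lim_{\tau\to+\infty}e^{i\tau M}R_ze^{-i\tau M}P_\ac(M)
$$
exists and commutes with $M$.

\begin{lemma}\label{lma.d1}
For bounded Borel $f$, we have $\jap{R_z^+f(M)u,u}=\int f(\eta)(d(z,\eta)-1)\,d\eta$.
\end{lemma}
\begin{proof}
The measure $\jap{R_z^+\1_E(M)u,u}$ is absolutely continuous, and its density is the a.e.\ limit of $\frac\eps\pi\jap{R_z^+w_{\eta+i\eps},w_{\eta+i\eps}}$. We compare this with \eqref{c5}. The singular part of $u$ contributes to neither limit, because $\eps\norm{(M-\eta-i\eps)^{-1}(u-u_\ac)}^2\to0$ a.e. By Plancherel's theorem,
$$
\frac\eps\pi\int_\bbR\norm{(R_z-R_z^+)(M-\eta-i\eps)^{-1}u_\ac}^2d\eta=2\eps\int_0^\infty e^{-2\eps\tau}\norm{(R_z-R_z^+)e^{-i\tau M}u_\ac}^2d\tau,
$$
which tends to zero with $\eps$. So the two limits agree a.e.
\end{proof}

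Call a bounded Borel set $E$ \emph{regular} if $\mu$ is absolutely continuous on $E$ with $\mu'\leq C_E$. There is an increasing sequence of regular sets with $\1_E(M)u\to u_\ac$.

\subsection{Confinement}
Let $E$ be regular, $h=\1_E(M)u$ and $y\geq1$. Consider
$$
F(t,\tau)=\jap{(A^*+L(t)-iy)^{-1}h_\tau,h_\tau}.
$$
We have
$$
\partial_\tau F=-i\bigl\langle[(M+1)^{-1},(A^*+L(t)-iy)^{-1}](M+1)h_\tau,(M+1)h_\tau\bigr\rangle.
$$
Apply Lemma~\ref{lma.b2} to $u(t)$ and conjugate by $J_t$. This shows that the commutator has trace norm at most $Cy^{-3/2}$, uniformly in $t$. By \eqref{A2},
$$
\int_0^\infty\abs{\partial_\tau F(t,\tau)}\,d\tau\leq C'_Ey^{-3/2}.
$$
Further, $F(t,\tau)-F(0,\tau)\to0$ as $\tau\to\infty$, since $L(t)$ is compact and $h_\tau\to0$ weakly. Hence both $F(t,t)$ and $F(0,\infty)=\jap{R_{iy}^+h,h}$ are within $2C'_Ey^{-3/2}$ of $F(0,0)$.

Put $k_y(x)=y^2/(x^2+y^2)$. Then
$$
y\Im F(t,t)=\int k_y\abs{\1_E(M_t)u(t)}^2dx,\qquad y\Im F(0,\infty)=\int_E\int k_y\,d\nu_\eta\,d\eta.
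$$
As $y\to\infty$ we have $y\Im F(0,0)\to\norm h^2$. So both displayed quantities tend to $\norm h^2$, the first one uniformly in $t$. Letting $E$ increase, we obtain part (ii) and the equality $\nu_\eta(\bbR)=\mu'(\eta)$ a.e. In particular,
\begin{equation}
\iint g(x,\eta)\,dx\,d\eta=\norm{u_\ac}^2.
\label{d1}
\end{equation}

\subsection{A Szeg\H{o} limit theorem}
We prove (iv) in three steps.

\emph{Step 1: the determinant.} For self-adjoint trace class $L$, the operator $I+LR_z$ is invertible. Let $\ell(L)=\log\det(I+LR_z)$ be the continuous branch with $\ell(0)=0$. Along a path, its derivative is $\Tr(\dot L(A^*+L-z)^{-1})$. So by Lemma~\ref{lma.b1},
\begin{equation}
2\pi\,\ell(L(T))=\int_0^T\!\!\int\frac{\abs{u(t,x)}^2}{x-z}\,dx\,dt.
\label{d2}
\end{equation}
Moreover,
\begin{equation}
\abs{\ell(L)-\ell(L')}\leq\frac{\norm{L-L'}_1}{\Im z},\qquad\abs{\Im\ell(L)-\Im\ell(L')}\leq\pi\rank(L-L').
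\label{d3}
\end{equation}
For the second bound, note that along a real line of rank one perturbations the determinant is an affine function without zeros.

\emph{Step 2: removing the singular part.} Let $h=u-u_\ac$ and $0<\eps<1$. Choose a compact null set $Z$ with $\norm{h-\1_Z(M)h}<\eps$. Partition $\bbR$ into intervals $\Delta$ of length $\eps/T$. Only $o(T)$ of them meet $Z$. Let $\Pi$ be the orthogonal projection onto the span of the vectors $\1_{\Delta\cap Z}(M)h$. Then $\rank\Pi=o(T)$, and $\norm{(I-\Pi)h_\tau}\leq C\eps$ for $0\leq\tau\leq T$.

It follows that $L(T)-L_{u_\ac}(T)$ is the sum of a self-adjoint operator of rank at most $2\rank\Pi$ and one of trace norm at most $C\eps T$. Since $\eps$ is arbitrary, \eqref{d3} gives
$$
\Im\ell(L(T))-\Im\ell(L_{u_\ac}(T))=o(T).
$$

\emph{Step 3: the absolutely continuous part.} Now let $h=\1_E(M)u$ with $E$ regular. Define $B_T:L^2(0,T)\to H^2(\bbR)$ by $B_Tf=(2\pi)^{-1/2}\int_0^Tf(\tau)h_\tau\,d\tau$. Then $L_h(T)=B_TB_T^*$ and $\norm{B_T}^2\leq C_E$. The squared Hilbert--Schmidt norms of $B_T$ and $(R_z-R_z^+)B_T$ are $O(T)$ and $o(T)$ respectively. Thus
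$$
\norm{B_T^*R_zB_T-B_T^*R_z^+B_T}_1=o(T).
$$
By Lemma~\ref{lma.d1}, $B_T^*R_z^+B_T$ is the truncated Wiener--Hopf operator with symbol $\1_E(d-1)$. For $\Im z>C_E$, expand $\ell(L_h(T))=\log\det(I+B_T^*R_zB_T)$ in a power series and use \eqref{A3}. This gives
$$
\frac{2\pi}T\ell(L_h(T))\to\int_E\log d(z,\eta)\,d\eta.
$$
By \eqref{d3} and Vitali's theorem, the same holds for all $z\in\bbC_+$.

We have $\norm{L_h(T)-L_{u_\ac}(T)}_1\leq T\norm u\norm{h-u_\ac}$, so we may let $E$ increase. Together with Step 2, \eqref{d2} and \eqref{a3}, this yields
$$
\frac1T\int_0^T\!\!\int\Im\frac1{x-z}\,\abs{u(t,x)}^2dx\,dt\to\iint\Im\frac1{x-z}\,g(x,\eta)\,dx\,d\eta.
$$
For measures of bounded mass, convergence of the Poisson integrals implies vague convergence. With \eqref{d1}, this proves (iv).

\subsection{Escape of the singular part}
Let $f(t)=u(t)-u_\ac(t)$. By (ii), the quantity $\eps(y)=\sup_t\norm{(1-k_y)u_\ac(t)}$ tends to zero as $y\to\infty$. Since $f(t)\perp u_\ac(t)$,
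$$
\int k_y\abs{u(t)}^2dx\geq\norm{u_\ac}^2+\int k_y\abs{f(t)}^2dx-3\norm u\eps(y).
$$
By (iv), the time average of the left hand side has a limit not exceeding $\norm{u_\ac}^2$. So
$$
\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int k_y\abs{f(t)}^2dx\,dt\leq3\norm u\eps(y).
$$
The left hand side increases with $y$, hence it is zero. By (i), $\sum_ju_j(t)\to0$ in $L^2_{\rm loc}$, and the second half of (iii) follows. \qed

\begin{remark}\label{rmk.d1}
The function
$$
u(t,x)=\frac{2e^{-it}}{x+\tan x-2t+i}
$$
is a solution with $\mu$ a single atom, and it never approaches a soliton. To see this, replace $\tan x$ by the symmetric partial sums of its partial fraction expansion. Composition with the resulting rational maps preserves Lebesgue measure (Boole's theorem) and commutes with $\bbP$. So it turns the soliton $2e^{-it}/(x-2t+i)$ into rational solutions; on the circle this device appears in \cite{X}.

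These solutions converge a.e.\ to $u(t)$. They and $u(t)$ all have squared norm $4\pi$, because $-e^{it}u(t,z)/2$ is a bounded Herglotz function, asymptotic to $-1/z$ at $i\infty$, whose imaginary part on $\bbR$ is $\abs u^2/4$. So the convergence holds in $H^2(\bbR)$, and $u(t)$ is a solution. Finally, $H_uu=iu$, and $\abs{u(t+\pi/2,x+\pi)}=\abs{u(t,x)}$.
\end{remark}

\section{Hankel operators with jumps}\label{sec.e}

From now on $u$ has the form \eqref{a4}. In particular $M$ is bounded, and we put $\Lambda=\norm M+1$.

\subsection{Continuation of the resolvent}
We work in the Fourier representation $L^2(0,\infty)$. There $M=\Gamma\Gamma^*$, where $\Gamma$ has the kernel $\wh u(\xi+\xi')/2\pi$. Thus
$$
\Gamma=\sum_k\kappa_kE_k\Gamma_0E_k+\Gamma_r,
$$
where $E_k$ is multiplication by $e^{-ix_k\xi}$ and $\Gamma_0$ has the kernel $1/(\pi(\xi+\xi'+2))$. The operator $\Gamma_0$ is diagonalised by the Mehler--Fock transform (see \cite{Y2}). Namely, the Legendre functions $e_\tau(\xi)=P_{-1/2+i\tau}(1+\xi)$ satisfy
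\begin{equation}
\Gamma_0e_\tau=\frac{e_\tau}{\cosh\pi\tau},\qquad\int_0^\infty\abs f^2d\xi=\int_0^\infty\Bigl|\int_0^\infty fe_\tau\,d\xi\Bigr|^2\tau\tanh(\pi\tau)\,d\tau.
\label{e1}
\end{equation}
Let $Q$ be multiplication by $(1+\xi)^{-\gamma}$; recall that $0<\gamma<\frac12$.

\begin{lemma}\label{lma.e1}
Let $\eta>0$. Near $\eta$, the function $Q(M-\lambda)^{-1}Q$ continues from each half-plane meromorphically in $\lambda$ if $\eta$ is not a threshold, and in $\sqrt{\lambda-\eta}$ if it is. Above the largest threshold, the spectrum of $M$ is discrete.
\end{lemma}
\begin{proof}
\emph{Step 1: one jump.} The function $e_\tau$ is even and entire in $\tau$, and Laplace's integral gives $\abs{e_\tau(\xi)}\leq C(1+\xi)^{-1/2+\abs{\Im\tau}}\log(2+\xi)$ for $\abs{\Im\tau}<\gamma$. So the rank one operator $\Pi_\tau$ with the kernel $(Qe_\tau)(\xi)(Qe_\tau)(\xi')$ is analytic in this strip. For large $N$, up to a term analytic near $\eta$,
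$$
Q(\Gamma_0^2-\lambda)^{-1}Q=\frac12\int_{-N}^N\frac{\tau\tanh\pi\tau}{1-\lambda-\tanh^2\pi\tau}\,\Pi_\tau\,d\tau.
$$
For $\eta\neq1$, a small deformation of the contour gives an analytic continuation. For $\eta=1$, push the contour above the small pole $\tau_0\in\bbC_+$, where $\tanh^2\pi\tau_0=1-\lambda$. The residue is $-\tau_0\Pi_{\tau_0}/(2\pi\lambda)$. So the continuation is analytic in $\sqrt{1-\lambda}$, and in particular bounded.

\emph{Step 2: a parametrix.} Let $\mathfrak C$ be the class of operators $QBQ$ with $B$ compact. It is stable under left and right multiplication by $E_k^{\pm1}$ and $\Gamma_0$, because $Q^{-1}\Gamma_0Q$ is bounded by the weighted Hilbert inequality. It contains $\Gamma_r$, since the Hilbert--Schmidt norm of $Q^{-1}\Gamma_rQ^{-1}$ is at most $C\norm r_{W^{s,2}}$. For $j\neq k$, an integration by parts bounds the kernel of $\Gamma_0E_jE_k^*\Gamma_0$ by
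\begin{equation}
C\abs{x_j-x_k}^{-1}(1+\xi)^{-1}(1+\xi')^{-1},
\label{e2}
\end{equation}
so this operator is in $\mathfrak C$ as well. With $M^{(k)}=\abs{\kappa_k}^2E_k\Gamma_0^2E_k^*$, we conclude that
$$
M'=M-\sum_kM^{(k)}\in\mathfrak C,\qquad M^{(j)}M^{(k)}\in\mathfrak C\quad(j\neq k).
$$
Put $\mathcal G=\sum_k(M^{(k)}-\lambda)^{-1}+(K-1)/\lambda$. Then
$$
(M-\lambda)\mathcal G=I+M'\mathcal G+\frac1\lambda\sum_{j\neq k}M^{(j)}M^{(k)}(M^{(k)}-\lambda)^{-1}.
$$
Above the largest threshold, this shows that $M-\lambda$ is Fredholm. In general it gives $(M-\lambda)\mathcal GQ=Q(I+\mathcal K(\lambda))$, where $\mathcal K(\lambda)$ is compact, tends to zero at infinity and continues as in Step 1. Hence
\begin{equation}
Q(M-\lambda)^{-1}Q=Q\mathcal GQ\,(I+\mathcal K(\lambda))^{-1},
\label{e3}
\end{equation}
and the analytic Fredholm theorem completes the proof.
\end{proof}

\begin{lemma}\label{lma.e2}
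For fixed $x_k$ and $\kappa_k$, the set of $r$ for which $u$ is non-resonant is open and dense in $H^2(\bbR)\cap W^{s,2}(\bbR)$.
\end{lemma}
\begin{proof}
We first show that the set is non-empty. Take the datum $u$ with $r=0$ and with the points $Nx_k$ in place of $x_k$. By \eqref{e2}, $\norm{\mathcal K}=O(1/N)$ near the thresholds. So for large $N$ this datum is non-resonant, by \eqref{e3}. The dilated function $u(Nx)$ is also non-resonant, and it has the form \eqref{a4} with the original points.

Now let $u$ be any non-resonant datum. By Lemma~\ref{lma.e1}, $Q(M-\lambda)^{-1}Q$ has limits $Y_k$ at the thresholds from $\bbC_+$. Replacing $r$ by $r+\theta r'$, $\theta\in\bbR$, adds to $M$ an operator $QB_\theta Q$. Here $B_\theta$ is compact, polynomial in $\theta$, and small if $\theta r'$ is small. By the resolvent identity, the new datum is non-resonant if all $I+B_\theta Y_k$ are invertible. This holds for small $\theta r'$. By the analytic Fredholm theorem, it also holds for all $\theta$ outside a discrete set.
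\end{proof}

\subsection{The jump matrix}
Assume that $u$ is non-resonant. Let $Z$ consist of the thresholds and of the positive poles in Lemma~\ref{lma.e1}. This set is bounded and can accumulate only at zero. Since $u\in\Ran Q$, the measure $\mu$ is absolutely continuous off $Z$. So $u_{\rm sc}=0$, and all $\sigma_j$ lie in $Z$.

The vectors $u$, $v_z$, $H_uv_z$, $H_uu$ and $uv_z$ belong to $\Ran Q$, and now $\chi_\lambda(z)=-\jap{(M-\lambda)^{-1}H_uu,uv_z}$. By \eqref{c1}, $\Psi_\pm$ continue as in Lemma~\ref{lma.e1}. In particular they are analytic in an open set $\calO$, independent of $z$, which is a union of discs centred at the points of $(0,\infty)\setminus Z$. By Lemma~\ref{lma.c2} the same is true of $\Psi^t_\pm$, and \eqref{c6} holds in $\calO$.

\begin{lemma}\label{lma.e3}
For $\lambda\in\calO$ we have
$$
G(z,\lambda)=I+\sum_k\frac{G_k(\lambda)}{x_k-z},\qquad d(z,\lambda)=1+\sum_k\frac{\rho_k(\lambda)}{x_k-z},
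$$
with $G_k$ analytic in $\calO$. On $(0,\infty)$, the functions $\rho_k$ are non-negative, integrable and locally H\"older continuous. If $x\in\bbR\setminus\{x_k\}$, $\eta\in(0,\infty)\setminus Z$ and $d(x,\eta)=0$, then $\eta\abs{b(x,\eta)}^2=1$.
\end{lemma}
\begin{proof}
Let $\vartheta\in C_0^\infty(\bbR\setminus\{x_k\})$. We claim that $\vartheta H_u$ is compact. Up to an element of $W^{s,2}$, whose Hankel operator is compact, $u$ equals $\bbP f$ with $f=i\sum_k\kappa_k\operatorname{sign}(x-x_k)e^{-\abs{x-x_k}}$. Now
$$
\vartheta\bbP(f\overline h)=[\vartheta,\bbP](f\overline h)+\bbP(\vartheta f\overline h),
$$
and both terms are compact in $h$, since $\vartheta,\vartheta f\in C_0^\infty$.

Let $\eta\in(0,\infty)\setminus Z$ and $\lambda=\eta\pm i\eps$. As $\eps\to0$, the quantities $\norm{Qw_\lambda}$ and $\eps\norm{w_\lambda}^2=\abs{\Im\jap{w_\lambda,u}}$ stay bounded. So $\sqrt\eps\,w_\lambda\to0$ weakly. Since $\lambda w_\lambda=Mw_\lambda-u$, the claim gives $\sqrt\eps\norm{\vartheta w_\lambda}\to0$.

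The measures $\eps\abs{w_\lambda}^2dx$ and $\eps w_\lambda(\overline{\phi_\lambda}-1)dx$ have bounded variation, and by the above their vague limit points are supported in $\{x_k\}$. Also $\eps\norm{w_\lambda}\to0$. So \eqref{c3} gives the stated form of $G(z,\eta)$, with $0\leq\rho_k\leq\mu'$ and $c(x,\eta)=-\eta\overline{b(x,\eta)}$ for real $x$. The last assertion of the lemma now follows from $ad-bc=1$.

Fix $K$ distinct points $z_l\in\bbC_+$. Each $G_k$ is a fixed linear combination of the matrices $G(z_l,\cdot)-I$. Hence $G_k$ is analytic in $\calO$, and the formula for $G$ persists there. At a threshold, $\Psi_\pm$ are bounded, hence analytic in the square root, so $G_k$ is H\"older continuous. At the other points of $Z$, $\rho_k$ is meromorphic and integrable, hence analytic.
\end{proof}

\subsection{The set $\Omega$}
As $d$ is real on the real $x$-axis, $g$ is the indicator function of $\Omega=\{d<0\}$. Call $x\notin\{x_k\}$ \emph{good} if the zeros of $d(x,\cdot)$ in $(0,\infty)$ lie outside $Z$ and are simple, and if $\abs{d(x,\cdot)}^{\pm1/2}$ is integrable on $(0,\Lambda)$.

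\begin{lemma}\label{lma.e4}
Almost every $x$ is good.
\end{lemma}
\begin{proof}
For each $\eta\in Z$, the function $d(\cdot,\eta)$ has finitely many zeros. At a zero of $d$ we have $\partial_xd=\sum_k\rho_k/(x_k-x)^2>0$. So off $Z$ the zero set is a countable union of analytic graphs $x=x(\eta)$. Multiple zeros of $d(x,\cdot)$ occur only at the critical values of these graphs, which form a countable set.

The function $d(x,\cdot)$ is integrable on $(0,\Lambda)$ because the $\rho_k$ are. Integrability of $\abs d^{-1/2}$ for a.e.\ $x$ follows from \eqref{A1} and Fubini's theorem.
\end{proof}

For good $x$, the zeros of $d(x,\cdot)$ can accumulate only at the origin, and $d(x,\eta)=1$ for $\eta>\norm M$. This proves Theorem~\ref{thm.a2}(i). We denote the upper and lower endpoints of $\Omega_x$ by
$$
\beta_j=\lambda_{2j-1},\qquad\alpha_j=\lambda_{2j}.
$$
They are the zeros of $d(x,\cdot)$, except that the last $\alpha_j$ may equal zero. We have $\partial_\eta d>0$ at $\beta_j$ and $\partial_\eta d<0$ at $\alpha_j>0$. So the analytic branches of zeros through these points satisfy
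\begin{equation}
\beta_j'(x)<0<\alpha_j'(x).
\label{e4}
\end{equation}

\section{Multiphase waves}\label{sec.f}

\subsection{The interpolation problem}
The algebra here is closely related to the inverse spectral formula of \cite{GG2} for finite rank Hankel operators on the circle. Consider \eqref{a5}, with $\beta_j$, $\alpha_j$ as above, and put
$$
\Delta=\prod_{j=1}^n\frac{\lambda-\beta_j}{\lambda-\alpha_j},\qquad W=-\frac P{\prod(\lambda-\beta_j)},\qquad F=\frac S{\prod(\lambda-\alpha_j)}.
$$
Then $W=-U/\lambda+O(\lambda^{-2})$ at infinity, and \eqref{a5} becomes
\begin{equation}
\bigl(\sqrt\lambda\,\Delta W+\omega_{2j-1}F\bigr)(\beta_j)=0,\qquad\bigl(\sqrt\lambda\,W+\omega_{2j}F/\Delta\bigr)(\alpha_j)=0.
\label{f1}
\end{equation}
Because the points interlace,
$$
\frac1\Delta=1-\sum_j\frac{m_j^2}{\beta_j-\lambda},\qquad\Delta=1+\sum_k\frac{\widetilde m_k^2}{\alpha_k-\lambda},
$$
with $m_j,\widetilde m_k>0$ and $\sum m_j^2=\sum\widetilde m_k^2=\sum(\beta_j-\alpha_j)$. Let $\alpha$, $\beta$, $D$, $\widetilde D$ be the diagonal matrices with entries $\alpha_j$, $\beta_j$, $\omega_{2j-1}$, $\overline{\omega_{2j}}$. Set
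$$
O_{kj}=\frac{\widetilde m_km_j}{\beta_j-\alpha_k},\qquad T=D\beta^{-1/2}O^*\alpha^{1/2}\widetilde DO,\qquad e=D\beta^{-1/2}m.
$$

\begin{lemma}\label{lma.f1}
The spectral radius of $T$ is less than one. Problem \eqref{a5} has a unique solution. With $p=(I-T)^{-1}e$ and $q=\widetilde DOp$, it is given by
\begin{equation}
W=\sum_j\frac{m_jp_j}{\beta_j-\lambda},\qquad F=1-\sum_k\frac{\widetilde m_k\sqrt{\alpha_k}\,q_k}{\alpha_k-\lambda},\qquad U=\sum_jm_jp_j.
\label{f2}
\end{equation}
Moreover,
\begin{gather}
pp^*=I+\sum_{l\geq1}\bigl(T^l+(T^*)^l\bigr),\label{f3}\\
\abs F^2/\Delta+y\Delta\abs W^2=1\quad\text{at }\lambda=-y<0,\qquad\abs U\leq C_n\sqrt{\lambda_1}.\label{f4}
\end{gather}
\end{lemma}
\begin{proof}
Evaluating $1/\Delta$ and its derivative at $\alpha_k$, we see that the $k$th row of $O$ is a unit eigenvector of $\beta-mm^*$ with eigenvalue $\alpha_k$. So $O$ is orthogonal and $O^*\alpha O=\beta-mm^*$. It follows that $TT^*=I-ee^*$, and that
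$$
\beta^{1/2}T\beta^{-1/2}=DO^*\widetilde D\,\alpha^{1/2}O\beta^{-1/2}
$$
is a contraction too.

Let $\abs\zeta=1$ and $X=\Ker(T-\zeta)$. For a contraction, this kernel equals $\Ker(T^*-\overline\zeta)$, so $X\perp e$. The same fact for the second contraction gives $\beta^{1/2}X=\beta^{-1/2}X$. Thus $X$ is invariant under $\beta$, and so it is spanned by coordinate vectors. No coordinate of $e$ vanishes, hence $X=\{0\}$. This proves the first statement.

Write the unknowns as $W=\sum m_jp_j/(\beta_j-\lambda)$ and $F=1-\sum\widetilde m_kf_k/(\alpha_k-\lambda)$. Conditions \eqref{f1} read
$$
\beta^{1/2}p=D(m+O^*f),\qquad f=\alpha^{1/2}\widetilde DOp.
$$
Eliminating $f$ gives $p=e+Tp$, which proves unique solvability and \eqref{f2}. Identity \eqref{f3} follows from $pp^*=(I-T)^{-1}(I-TT^*)(I-T^*)^{-1}$.

Let $F^*(\lambda)=\overline{F(\overline\lambda)}$, and similarly for $W$. By \eqref{f1}, the simple poles of the rational function $FF^*/\Delta-\lambda\Delta WW^*$ cancel. So it equals its value $1$ at infinity, which is the identity in \eqref{f4}. As $\Delta(-y)\geq1$, we get $\abs{P(-y)}\leq3^n\lambda_1^{n-1/2}$ for $\lambda_1\leq y\leq2\lambda_1$. This bounds the top coefficient of $P$ by $C_n\sqrt{\lambda_1}$.
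\end{proof}

\subsection{Averaging}
Let $\omega_j(x)$ be any measurable unimodular functions, and define $V_n$ as in Theorem~\ref{thm.a2}. Let $\Delta_n$, $W_n$, $F_n$ be the functions of $(t,x,\lambda)$ built from the same interpolation data. With $dS$ denoting area measure, set
$$
\calN_{t,n}(x)=\int_{\abs\lambda<2\Lambda}\bigl(\abs{W_n}^2+\abs{F_n-1}^2\bigr)\abs{\Im\lambda}^2dS(\lambda).
$$

\begin{lemma}\label{lma.f2}
For every measurable $X\subset\bbR$ and all $y,R>0$,
\begin{gather}
\limsup_{t\to\infty}\int_X\abs{V_n}^2dx\leq\int_X\abs{\Omega_x}\,dx,\label{f5}\\
\limsup_{t\to\infty}\int_{-n}^n\abs{V_n-yW_n(-y)}^2dx\leq\Lambda^2\abs\Omega/y^2,\label{f6}\\
\limsup_{t\to\infty}\abs{\{x\in X:\calN_{t,n}(x)>R\}}\leq C\abs X/R,\label{f7}
\end{gather}
with $C$ independent of $n$. Also, Theorem~\ref{thm.a2}{\rm(iii)} holds with $V_n$ in place of $u_\ac$.
\end{lemma}
\begin{proof}
Fix $n$. The good points can be split into countably many bounded measurable pieces with the following properties. On each piece, the number of endpoints used in $V_n$ is constant, and their mutual distances are bounded below. Each of these endpoints either vanishes identically or coincides with one analytic branch. The branches satisfy \eqref{e4} on an open interval containing the piece.

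On such a piece, $T$ stays in a compact set of matrices of spectral radius less than one. So the series \eqref{f3} and $p=\sum T^le$ converge uniformly in $t$ and $x$. The dependence on $t$ enters $D$ and $\widetilde D$ through $e^{-it\beta_j(x)}$ and $e^{it\alpha_k(x)}$. By \eqref{e4}, each entry of $T^l$ or $T^{l-1}e$, $l\geq1$, is a finite sum of terms
\begin{equation}
f(x)e^{it\varphi(x)},\qquad f\in L^\infty,\quad\varphi\text{ analytic},\quad\varphi'>0.
\label{f8}
\end{equation}
By the Riemann--Lebesgue lemma, $pp^*\to I$ weak-$*$ on the piece. The matrix $qq^*$ is given by \eqref{f3} with $T$ replaced by $\widetilde DOD\beta^{-1/2}O^*\alpha^{1/2}$. So $qq^*\to I$ for the same reason.

Now use \eqref{f2}. On each piece, the weak limits of $\abs U^2$, $\abs{U-yW_n(-y)}^2$ and $\calN_{t,n}$ are bounded by $\abs{\Omega_x}$, $\Lambda^2\abs{\Omega_x}/y^2$ and a constant $C(\Lambda)$ respectively. Finitely many pieces cover any set of finite measure up to an arbitrarily small remainder. On the remainder the first two functions are bounded, by \eqref{f4}. This proves \eqref{f5} and \eqref{f6}, and Chebyshev's inequality gives \eqref{f7}.

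The same argument shows that $V_n$ is approximated in $L^2$, uniformly in $t$, by finite sums of terms \eqref{f8} with $f\in C_0^\infty$. For each such term, the last assertion follows by non-stationary phase.
\end{proof}

\section{Completing the proof of Theorem~\ref{thm.a2}}\label{sec.g}

\subsection{The scalar factor and the phases}
Fix a good $x$, and put
$$
\Delta(\lambda)=\exp\int_{\Omega_x}\frac{d\eta}{\eta-\lambda},\qquad\delta(\lambda)=\exp\frac1{2\pi i}\int_0^\Lambda\frac{\log\abs{d(x,\eta)}+i\pi\1_{\Omega_x}(\eta)}{\eta-\lambda}\,d\eta.
$$
Then $\Delta=\prod_j\frac{\lambda-\beta_j}{\lambda-\alpha_j}$, and $\Delta_n/\Delta\to1$ locally uniformly in $\bbC\setminus\{0\}$. The Plemelj formulas give $\delta_+=d\delta_-$ and $\abs{\delta_+\delta_-}=\abs\Delta$ on the positive semi-axis. On the negative semi-axis, $\abs\delta^2=\Delta$. We need three further properties.

First, $\abs\delta^{\pm1}\leq C\abs{\Im\lambda}^{-2}$ on bounded sets. Indeed, $\abs\Delta^{\pm1/2}\leq C/\abs{\Im\lambda}$. Also, $\log\abs\delta-\frac12\log\abs\Delta$ is the Poisson integral of $\pm\frac12\log\abs d$, and Jensen's inequality applies because $\abs d^{\pm1/2}$ is integrable.

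Secondly, $\delta^{\pm1}$ is bounded near each point of $Z$, since the density is H\"older continuous there.

Thirdly, $\delta_\pm$ continue analytically and without zeros across $(0,\infty)\setminus Z$, with these exceptions:
\begin{equation}
\delta_+\text{ has a simple zero at }\beta_j,\qquad\delta_-\text{ has a simple pole at }\alpha_j.
\label{g1}
\end{equation}
Indeed, near $\beta_j$ the density differs by an analytic function from the boundary value of $\log(\lambda-\beta_j)$ taken from $\bbC_+$. Near $\alpha_j$ the same holds with $\log(\alpha_j-\lambda)$ and $\bbC_-$.

So $\Theta=\delta_+\delta_-/\Delta$ is analytic and unimodular at each $\lambda_j>0$. We define
\begin{equation}
\omega_j(x)=-\sqrt{\lambda_j}\;b(x,\lambda_j)/\Theta(\lambda_j),
\label{g2}
\end{equation}
and $\omega_j=1$ if $\lambda_j=0$. These functions are measurable, and they are unimodular by Lemma~\ref{lma.e3}.

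\subsection{A Liouville argument}
Keep $x$ fixed, and let $(\omega_j)$ be any unimodular sequence. Let $W,F$ be meromorphic on the Riemann sphere minus the origin. We call the pair $(W,F)$ \emph{admissible} for this sequence if:
\begin{itemize}
\item $W$ has at most simple poles at the $\beta_j$, $F$ has at most simple poles at the $\alpha_j$, and there are no other poles;
\item $W(\infty)=0$, $F(\infty)=1$, and \eqref{f1} holds at all positive endpoints;
\item $y\Delta\abs W^2\leq1$ and $\abs F^2\leq\Delta$ at every $\lambda=-y<0$;
\item near the origin, $W$ and $F$ are bounded by a power of $1/\abs{\Im\lambda}$.
\end{itemize}

\begin{lemma}\label{lma.g1}
All pairs admissible for the same sequence have the same value of $\lim_{\lambda\to\infty}\lambda W(\lambda)$.
\end{lemma}
\begin{proof}
For two such pairs, consider $\mathcal W=W\widetilde F-\widetilde WF$. By \eqref{f1}, $\Delta\mathcal W$ vanishes at each $\beta_j$, and $\mathcal W/\Delta$ vanishes at each $\alpha_j>0$. So $\mathcal W$ is analytic away from the origin. By Lemma~\ref{lma.A1}, it has at most a pole there. The bound $\abs{\mathcal W(-y)}\leq2y^{-1/2}$ excludes a pole. Since $\mathcal W(\infty)=0$, we get $\mathcal W=0$, and the coefficient of $1/\lambda$ gives the claim.
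\end{proof}

\subsection{Proof of Theorem~\ref{thm.a2}(ii), (iii)}
It suffices to let $t$ run through an arbitrary countable unbounded set. We fix such a set, and a bounded interval $X$. Below, $w$ and $\phi$ are associated with $u(t)$.

\emph{Step 1: passing to real $x$.} Let $\varpi(z)=\prod_k\frac{z-x_k}{z+i}$. By Lemma~\ref{lma.e3}, the entries of $\varpi(G-I)$ are bounded rational functions in $H^2(\bbR)$. So by \eqref{c6} and its inverse, $\varpi w_\pm$ and $\varpi(\phi_\pm-1)$ belong to $H^2(\bbR)$ for non-real $\lambda\in\calO$, with norms locally $O(1/\abs{\Im\lambda})$. Apply Lemma~\ref{lma.A1} to their pairings with finite combinations of reproducing kernels. It shows that these four functions are locally bounded, hence analytic, on $\calO$ with values in $H^2(\bbR)$.

The Taylor series of an $L^2$-valued analytic function converges for a.e.\ $x$. So for a.e.\ $x$ and all our $t$, we obtain scalar functions $w$, $\phi$ of $\lambda$ with the following properties. They are analytic off $[0,\norm M]$ and satisfy \eqref{c2}. At infinity, $\phi\to1$ and $\lambda w\to-u(t,x)$. They have continuations $w_\pm$, $\phi_\pm$ to $\calO$, and there
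\begin{equation}
w_+=d\,w_-+be^{-it\lambda}\phi_-,\qquad\phi_-=d\,\phi_+-ce^{it\lambda}w_+.
\label{g3}
\end{equation}

\emph{Step 2: a control function.} Let $\eta\in Z$ and $f(t)=\1_{\{\eta\}}(M_t)u(t)$. As $\eps\to0$, the functions $\eps w_{\eta+i\eps}$ and $\eps(\phi_{\eta+i\eps}-1)$ converge in $L^2$, uniformly in $t$, to unimodular multiples of $f(t)$ and $H_{u(t)}f(t)$. By Lemma~\ref{lma.b3}(i), (iii), both limits tend to zero in $L^2(X)$ as $t\to\infty$.

We can therefore choose points $\zeta_l\in\bbC_+$ and times $T_l$ as follows. We have $\Im\zeta_l\to0$, every point of $Z$ equals $\Re\zeta_l$ for infinitely many $l$, and
$$
\int_Xs_l(t,x)\,dx\leq4^{-l}\quad\text{for }t\geq T_l,\qquad s_l=(\Im\zeta_l)^2\bigl(\abs{w_{\zeta_l}}^2+\abs{\phi_{\zeta_l}-1}^2\bigr).
$$
Then the function
$$
\calN_t(x)=\int_{\abs\lambda<2\Lambda}\bigl(\abs w^2+\abs{\phi-1}^2\bigr)\abs{\Im\lambda}^2dS(\lambda)+\sum_{l:\,T_l\leq t}2^ls_l(t,x)
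$$
satisfies $\sup_t\int_X\calN_t\,dx<\infty$.

\emph{Step 3: compactness.} Fix a good $x\in X$ as in Step 1, and fix $R$. Consider sequences $t\to\infty$, $n\to\infty$ along which $\calN_t(x)\leq R$ and $\calN_{t,n}(x)\leq R$. We claim that
\begin{equation}
u(t,x)-V_n(t,x)\to0.
\label{g4}
\end{equation}
We may pass to subsequences, so we assume that $\omega_j(x)e^{-it\lambda_j}\to\omega_j^\infty$ for each $j$.

By the mean value inequality, $\abs w+\abs\phi\leq C\abs{\Im\lambda}^{-2}$ for $\abs\lambda\leq3\Lambda/2$. Use the first relation \eqref{g3} in $\bbC_-$ and the second in $\bbC_+$. The exponentials are bounded there, so $w_+$ and $\phi_-$ satisfy the same estimate locally in $\calO$. By Lemma~\ref{lma.A1} and the maximum principle, we may assume that $w,\phi$ converge locally uniformly off $[0,\norm M]$, infinity included, and that $w_+,\phi_-$ converge locally uniformly in $\calO$.

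The exponentials tend to zero in the respective half-planes. So the limits satisfy
$$
w_+^\infty=d\,w^\infty\ \text{ in }\calO\cap\bbC_-,\qquad\phi_-^\infty=d\,\phi^\infty\ \text{ in }\calO\cap\bbC_+.
$$
Hence $W=w^\infty/\delta$ and $F=\phi^\infty\delta$ continue across $(0,\infty)\setminus Z$, as $w_+^\infty/\delta_+$ and $\phi_-^\infty\delta_-$. By \eqref{g1}, their poles there are of the allowed kind. At a point of $Z$ they have at most a pole, by Lemma~\ref{lma.A1}. Along the points $\zeta_l$ lying above it,
$$
\Im\zeta_l\,\bigl(\abs{W(\zeta_l)}+\abs{F(\zeta_l)}\bigr)\leq C(2^{-l/2}+\Im\zeta_l)\to0,
$$
so these singularities are removable.

At $\lambda_j>0$ we have $d=0$. So \eqref{g3} gives the exact relation
$$
w_+(\lambda_j)=b(x,\lambda_j)e^{-it\lambda_j}\phi_-(\lambda_j).
$$
Pass to the limit, and use \eqref{g2} and $\delta_+\delta_-=\Theta\Delta$. The result is \eqref{f1} with the phases $\omega_j^\infty$. The bounds on the negative semi-axis follow from \eqref{c2}, and the bound near the origin from the estimate for $\delta^{\pm1}$. Thus $(W,F)$ is admissible for $(\omega_j^\infty)$, and $u(t,x)\to-\lim_{\lambda\to\infty}\lambda W$.

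Similarly, $\abs{W_n}+\abs{F_n}\leq C\abs{\Im\lambda}^{-2}$ for $\abs\lambda\leq3\Lambda/2$. Apply Lemma~\ref{lma.A1}, after multiplying by $\lambda-\lambda_j$ near $\lambda_j$. A subsequence of $(W_n,F_n)$ then converges to a meromorphic pair $(\widetilde W,\widetilde F)$. This pair is admissible for $(\omega_j^\infty)$, by \eqref{f1}, \eqref{f4} and $\Delta_n/\Delta\to1$. Also $V_n(t,x)\to-\lim_{\lambda\to\infty}\lambda\widetilde W$. Now Lemma~\ref{lma.g1} gives \eqref{g4}.

\emph{Step 4: convergence in measure.} By Step 3, for a.e.\ $x\in X$,
$$
\lim_{n\to\infty}\limsup_{t\to\infty}\,\abs{u(t,x)-V_n(t,x)}\,\1_{\{\calN_t\leq R,\ \calN_{t,n}\leq R\}}(x)=0.
$$
By Step 2 and \eqref{f7}, the part of $X$ where the indicator vanishes has measure at most $C/R+o(1)$ as $t\to\infty$, with $C$ independent of $n$. Apply the reverse Fatou lemma in $t$ and dominated convergence in $n$, and then let $R\to\infty$. For every $\eps>0$ we get
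\begin{equation}
\lim_{n\to\infty}\limsup_{t\to\infty}\abs{\{x\in X:\abs{u(t,x)-V_n(t,x)}>\eps\}}=0.
\label{g5}
\end{equation}

\emph{Step 5: convergence in norm.} By \eqref{c2} and \eqref{f4}, the functions $yw_{-y}$ and $yW_n(-y)$ are bounded by $\sqrt y$. The first differs from $u(t)$ by at most $\Lambda\norm u/y$ in $L^2$. The second is close to $V_n$ by \eqref{f6}. So, as $t\to\infty$, the difference $u(t)-V_n(t)$ on $X$ is the sum of a function bounded by $2\sqrt y$ and a function of norm at most $C/y$, with $C$ independent of $n$.

Split $X$ into the set in \eqref{g5} and its complement. This gives
$$
\limsup_{n\to\infty}\limsup_{t\to\infty}\norm{u(t)-V_n(t)}_{L^2(X)}\leq\eps\abs X^{1/2}+C/y,
$$
so the left hand side is zero. By Theorem~\ref{thm.a1}(i), we may replace $u(t)$ by $u_\ac(t)$ here. If $X$ is large, then $u_\ac(t)$ is small outside $X$ by Theorem~\ref{thm.a1}(ii), and $V_n(t)$ is small there by \eqref{f5} and \eqref{d1}. This proves \eqref{a6}. Part (iii) follows from \eqref{a6} and Lemma~\ref{lma.f2}. \qed

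\subsection{Proof of Theorem~\ref{thm.a2}(iv)}\label{sec.g4}
The atoms lie in $Z$ above the largest threshold. So there are finitely many, and each is an isolated eigenvalue of finite multiplicity.

Let us check that $u_j\in\Dom A^*$. As $M$ is bounded, \eqref{b3} reads $MR_z=R_z(M+C_z)$, where
$$
C_zf=-f(z)H_uu-\tfrac i{2\pi}\jap{R_zf,u}u.
$$
We have $\norm{C_z}\to0$ as $\Im z\to\infty$. Take $\Im z$ large and integrate the resolvents of $M$ and $M+C_z$ over a small circle around $\sigma_j$. This shows that the eigenprojection of $M$ preserves $\Ran R_z=\Dom A^*$. This domain is dense, so it contains the whole eigenspace.

Put $z_j=\jap{A^*u_j,u_j}/\norm{u_j}^2$. An integration by parts in $\xi$ gives $\Im z_j=-\abs{I_+(u_j)}^2/(4\pi\norm{u_j}^2)$. This is negative, since $H_uu_j$ is a multiple of $u_j$ and $I_+(H_uu_j)=\jap{u,u_j}\neq0$.

With $h=ic_j(M-\sigma_j)^{-1}(u-u_j)$, we have $L(t)u_j=c_jtu_j-h+e^{-it(M-\sigma_j)}h$. Therefore
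$$
(A^*+L(t))u_j=(c_jt+z_j)u_j+f+e^{-it(M-\sigma_j)}h,
$$
with a fixed $f\perp u_j$. Apply \eqref{b1} to the vector $(A^*+L(t)-z)u_j$. With $a_j=-I_+(u_j)/2\pi i$, we obtain
$$
J_tu_j(x)=\frac{a_j+J_t\bigl(f+e^{-it(M-\sigma_j)}h\bigr)(x)}{x-c_jt-z_j}.
$$
The eigenvalue $c_j$ of $\mathcal V$ is simple. Also, $h$ is a combination of the other $u_k$ and of a vector in the continuous subspace. By Lemma~\ref{lma.b3}, for small $\eps$ the second term in the numerator tends to zero in $L^2(\abs{x-c_jt}<\eps t)$. It is bounded in $L^2(\bbR)$, so its contribution to $J_tu_j$ tends to zero in norm. Since $u_j(t)=e^{-it\sigma_j}J_tu_j$, the result follows from \eqref{a6}. \qed

\subsection{Proof of Corollary~\ref{cor.a3}}
Here $M=\Gamma_0^2$. So $u=u_\ac$, and $u$ is non-resonant by Step 1 of Lemma~\ref{lma.e1}. The first identity \eqref{e1} at $\xi=0$ gives $\int\wh ue_\tau\,d\xi=2\pi/\cosh\pi\tau$. With $\lambda=\cosh^{-2}\pi\tau$, we find
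$$
d\mu=\frac{2\pi\tau\tanh\pi\tau}{\cosh^2\pi\tau}\,d\tau=\tau\,\abs{d\lambda}.
$$
Hence $d(x,\lambda)=1-\tau/x$. So $\Omega_x$ is empty for $x<0$ and equals $(0,\cosh^{-2}\pi x)$ for $x>0$. For $n=1$ and $\lambda_2=0$ we have $U=\sqrt{\lambda_1}\,\omega_1$, and \eqref{a6} gives the claim. \qed

\appendix
\section{Analytic and operator theoretic background}\label{app}

\subsection{Growth near the real axis}
\begin{lemma}\label{lma.A1}
Let $\eta\in\bbR$, let $f$ be analytic in the closed disc $\abs{\lambda-\eta}\leq r$, and let $\abs f\leq C\abs{\Im\lambda}^{-k}$ there, with $k\in\mathbb N$. Then $\abs f\leq C(3/r)^k$ for $\abs{\lambda-\eta}\leq r/2$. A function analytic in a punctured neighbourhood of a real point, with a bound of this kind, has at most a pole at that point.
\end{lemma}
\begin{proof}
On the boundary circle, $\abs{(\lambda-\eta)^2-r^2}=2r\abs{\Im\lambda}$. Apply the maximum principle to $((\lambda-\eta)^2-r^2)^kf$. For the second statement, use discs whose radius is half the distance from the centre to the puncture.
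\end{proof}

\subsection{Cauchy transforms}
Let $\nu$ be a finite positive measure and $d(z)=1+\int\frac{d\nu(x)}{x-z}$. Then $d(z)=\exp\int\frac{g(x)}{x-z}dx$, where $g=\frac1\pi\arg d(x+i0)\in[0,1]$ and $\int g=\nu(\bbR)$. Also $1/d(z)=1-\int\frac{d\widetilde\nu(x)}{x-z}$ for a positive measure $\widetilde\nu$ of the same mass. So Kolmogorov's weak type inequality gives, for a bounded interval $X$,
\begin{equation}
\int_X\abs{d(x+i0)}^{-1/2}dx\leq C_X\bigl(1+\nu(\bbR)^{1/2}\bigr).
\label{A1}
\end{equation}

\subsection{Trace class scattering}
See \cite[Chapter 6]{Y1}. Let $M\geq0$ be self-adjoint, and let $B$ be bounded with $[(M+1)^{-1},B]$ of trace class. Pearson's theorem, in its resolvent form, states that $e^{i\tau M}Be^{-i\tau M}P_\ac(M)$ converges strongly as $\tau\to\infty$. The limit commutes with $M$.

Suppose that the spectral measure of a vector $h$ is absolutely continuous with density at most $C$. By Plancherel's theorem, $\int\abs{\jap{e^{-i\tau M}h,f}}^2d\tau\leq2\pi C\norm f^2$. Hence, for trace class $B$,
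\begin{equation}
\int_\bbR\abs{\jap{Be^{-i\tau M}h,e^{-i\tau M}h}}\,d\tau\leq2\pi C\norm B_1.
\label{A2}
\end{equation}

\subsection{Truncated Wiener--Hopf operators}
For $f\in L^1(\bbR)\cap L^\infty(\bbR)$, let $K_T$ be the operator in $L^2(0,T)$ with the kernel $\frac1{2\pi}\int e^{i(\tau-\tau')\eta}f(\eta)\,d\eta$. Then, for $n\geq1$,
\begin{equation}
\lim_{T\to\infty}\frac{2\pi}T\Tr K_T^n=\int f(\eta)^nd\eta.
\label{A3}
\end{equation}
This goes back to \cite{K}. For such $f$ it follows from the fact that the commutator of the convolution operator on $\bbR$ with $\1_{(0,T)}$ has Hilbert--Schmidt norm $o(\sqrt T)$.

\end{document}
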